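\documentclass{amsart}
\usepackage{amssymb,amsthm,bm}
\usepackage[colorlinks]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{fact}[lemma]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}[lemma]{Notation}
\newtheorem{remark}[lemma]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}

\title[Uniform bounds in difference algebra]{Only finite and free groups yield uniform bounds\\ in difference algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider systems of polynomial difference equations whose shifts form a finitely generated group $G$, with solutions sought in fields.
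We show that the number of shifts needed to certify consistency can be bounded in terms of the size of the system if and only if $G$ is finite or free.
The same condition is necessary and sufficient for the theory of fields with an action of $G$ to have a model companion.
This settles the classification problem of Beyarslan and Kowalski for finitely generated groups.

For finitely presented groups, we extend both statements to polynomial PDEs with delays.
If such a group is not free and has an element of infinite order, we also show that no algorithm decides whether all solutions of one system extend to solutions of another.
\end{abstract}

\maketitle

\section{Introduction}

A uniform bound in differential or difference algebra says that a question about a system of equations can be answered after differentiating or shifting the system a number of times that depends only on its size.
Li, Ovchinnikov, Pogudin, and Scanlon~\cite{LOPS} showed that computable bounds follow from the mere termination of an algorithm, as long as the algorithm works in models of a complete decidable theory.
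They applied this to differentially closed fields, deduced a bound for PDEs with one delay, and named difference and differential-difference algorithms as the next targets.
For one shift, the required theories come from the model companion of difference fields~\cite{Macintyre,CH}.

Equations with several delays, or with a delay and a symmetry, involve the action of a group $G$.
We determine the groups for which uniform bounds, and the theories behind them, exist.
For finitely generated $G$ and solutions in fields, both questions have the same answer: $G$ must be finite or free.
The bound in question is the size at which a \emph{kernel}, that is, a finite piece of a solution, is guaranteed to come from a consistent system.
For commuting derivations, such a bound exists~\cite{Pierce,GLS}, and it underlies the effective differential Nullstellensatz.

The existence of a model companion for fields with a $G$-action has been studied group by group.
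There is one if $G$ is free~\cite{Hrushovski,KP,Sjogren}, finite~\cite{Sjogren,HK}, or equal to $\QQ$~\cite{Medvedev}.
Hrushovski showed that there is none for $\ZZ^2$ (see~\cite{Kikyo,BK26}).
Beyarslan and Kowalski~\cite{BK19} posed the problem of finding all groups that have one, and first conjectured that, among finitely generated groups, these are the virtually free ones.
They later proved~\cite{BK24} that there is no model companion if the profinite completion of $G$ is far from projective, which covers all infinite virtually free groups that are not free.
They also settled the case of torsion abelian groups~\cite{BK23}.
To our knowledge, the problem has remained open for general finitely generated groups.
In particular, the criterion of~\cite{BK24} depends on the finite quotients of $G$, of which there may be none.
We solve the problem for every group that is not locally finite.

Our proof follows the outline of Hrushovski's example: an algebraic extension is incompatible with the group action, the incompatibility is moved arbitrarily far away, and it disappears in an ultraproduct.
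The incompatibility for commuting shifts is classical in difference algebra; see~\cite{Bentsen}.
What we add is a way to carry out both steps for an arbitrary group.
First, every nonzero second homology group of $G$ with coefficients modulo a prime $\ell$ gives elements whose $\ell$-th roots cannot be adjoined.
Second, in every infinite group, the existence of these roots can be made to depend on whether given elements lie in one orbit.
If all these homology groups vanish, then either $G$ is free, by Dunwoody's theorem~\cite{Dunwoody}, or its relations impose infinitely many independent conditions on a linear system.

Our results have three limitations.
First, they concern solutions in fields.
Solutions in sequences, which are used for the delay equations in~\cite{OPS,LOPS}, behave differently: there, consistency is undecidable both for $\ZZ^2$ and for two free shifts~\cite{PSW}, and we do not classify the groups in that setting.
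Second, for groups that are not finitely presented, one case of our proof uses characteristic two, so the classification restricted to characteristic zero is proved for finitely presented groups.
Third, our undecidability result is about extending solutions, and we leave open whether plain consistency in fields is decidable for $\ZZ^2$.

Section~\ref{sec:notation} fixes the terminology, and Section~\ref{sec:main} states the results.
Section~\ref{sec:positive} treats finite and free groups, and Section~\ref{sec:negative} treats all the others.
The applications to delay PDEs are in Section~\ref{sec:delay}.

\section{Basic notions and notation}\label{sec:notation}

\begin{definition}[$G$-fields]
Let $G$ be a group.
\begin{itemize}
\item A \emph{$G$-field} is a field with an action of $G$ by automorphisms, not necessarily faithful. Extensions of $G$-fields are required to respect the action.
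\item $T_G$ is the theory of $G$-fields in the language of rings with one function symbol for each element of $G$.
\end{itemize}
\end{definition}

\begin{definition}[Difference polynomials]
Let $k$ be a $G$-field and $\bm{y}=y_1,\ldots,y_r$.
\begin{itemize}
\item $k[\bm{y}_\infty]$ is the polynomial ring over $k$ in the variables $hy_i$, where $h\in G$ and $1\leqslant i\leqslant r$. The action extends to it by $g(hy_i):=(gh)y_i$.
\item A \emph{solution} of $F\subset k[\bm{y}_\infty]$ in a $G$-field $L\supset k$ is a tuple $\bm{a}\in L^r$ such that $F$ vanishes under $hy_i\mapsto h(a_i)$. The system $F$ is \emph{consistent} if it has a solution in some $G$-field extension of $k$.
\item $k$ is \emph{existentially closed} if every finite consistent system over $k$ has a solution in $k$.
\end{itemize}
\end{definition}

The theory $T_G$ is inductive.
Hence, every $G$-field has an existentially closed extension, and $T_G$ has a model companion if and only if the existentially closed $G$-fields form an elementary class~\cite[Chapter~8]{Hodges}.

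\begin{notation}
If $G$ is finitely generated, we fix a finite generating set $S=S^{-1}$ that does not contain $1$.
We write $|g|$ for the word length and set
\[
G(B):=\{g\in G\mid |g|\leqslant B\},\qquad k[\bm{y}_B]:=k[hy_i\mid h\in G(B),\ 1\leqslant i\leqslant r].
\]
\end{notation}

The next definition adapts Cohn's difference kernels~\cite{Cohn} to groups.

\begin{definition}[Kernels and uniform bounds]\label{def:kernel}
Let $G$ be finitely generated.
\begin{itemize}
\item A \emph{kernel of radius $B$} for $F\subset k[\bm{y}_B]$ is a prime ideal $P\subset k[\bm{y}_B]$ containing $F$ such that, for all $g\in G$,
\begin{equation}\label{eq:kernel}
f\in P\iff g(f)\in P\qquad\text{whenever } f,\ g(f)\in k[\bm{y}_B].
\end{equation}
\item $G$ \emph{has uniform bounds} if there is a function $B(r,s)\geqslant s$ with the following property. For every $G$-field $k$, a system $F\subset k[\bm{y}_s]$ in $r$ unknowns with $\deg F\leqslant s$ is consistent if and only if it has a kernel of radius $B(r,s)$.
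\end{itemize}
\end{definition}

The polynomials $f$ in~\eqref{eq:kernel} are exactly those in the variables $hy_i$ with $h$ in
\begin{equation}\label{eq:Dg}
D_g:=G(B)\cap g^{-1}G(B).
\end{equation}
This set is empty for all but finitely many $g$, and~\eqref{eq:kernel} is vacuous when it is empty.

\begin{remark}
The polynomials that vanish on a solution give kernels of all radii.
Conversely, suppose that $F$ has a kernel $P_B$ of every large radius $B$.
The polynomials that lie in $P_B$ for almost all $B$, with respect to a nonprincipal ultrafilter, form a $G$-stable prime ideal containing $F$, so $F$ is consistent.
Thus inconsistency is always detected at some finite radius, and the question is whether this radius is uniformly bounded.
\end{remark}

\begin{definition}[Delay PDEs]
Let $\Delta=\{\partial_1,\ldots,\partial_m\}$ with $m\geqslant 0$.
A \emph{$\Delta$-$G$-field} is a $G$-field of characteristic zero with $m$ derivations that commute with each other and with $G$.
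The notions above carry over to $\Delta$-$G$-fields, with differential polynomials in place of polynomials and prime differential ideals in place of prime ideals.
In the definition of uniform bounds, $s$ then also bounds the order of the derivatives in $F$.
\end{definition}

For the homology of groups, we refer to~\cite{Brown}.

\section{Main results}\label{sec:main}

\begin{theorem}[Classification of the groups with uniform bounds]\label{thm:main}
For a finitely generated group $G$, the following are equivalent:
\begin{enumerate}
\item $G$ is finite or free;
\item $G$ has uniform bounds;
\item $G$ has uniform bounds given by a computable function;
\item $T_G$ has a model companion.
\end{enumerate}
\end{theorem}

\begin{theorem}[Arbitrary groups]\label{thm:arbitrary}
Let $G$ be a group that is not locally finite.
Then $T_G$ has a model companion if and only if every finitely generated subgroup of $G$ is free.
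\end{theorem}

Both theorems are proved in Section~\ref{subsec:main}.
The next two are proved in Section~\ref{sec:delay}.

\begin{theorem}[Classification for delay PDEs]\label{thm:delay}
Let $G$ be finitely presented and $m\geqslant 0$.
The equivalences of Theorem~\ref{thm:main} hold with $\Delta$-$G$-fields in place of $G$-fields.
\end{theorem}

\begin{theorem}[Undecidability of extending solutions]\label{thm:undecidable}
Let $G$ be a finitely presented group that is not free and has an element of infinite order, and let $m\geqslant 0$.
\begin{enumerate}
\item There is a $\Delta$-$G$-field $k$ such that $\ZZ$ is definable in every existentially closed $\Delta$-$G$-field containing $k$. None of these fields has a decidable theory.
\item No algorithm decides, given finite systems $\Phi(\bm{x})$ and $\Psi(\bm{x},\bm{y})$ over $\QQ$, whether $\Psi(\bm{a},\bm{y})$ is consistent for every solution $\bm{a}$ of $\Phi$ in every $\Delta$-$G$-field.
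\end{enumerate}
\end{theorem}

By part~(1), the decidability hypothesis of the method of~\cite{LOPS} fails for these groups.

\begin{example}
Let $G=\ZZ^2=\langle\sigma,\tau\rangle$ act on $\QQ(i,b)$, where $i^2=-1$ and $b$ is transcendental, by
\[
\sigma(i)=i,\quad \sigma(b)=-b,\qquad \tau(i)=-i,\quad \tau(b)=b.
\]
If $x^2=b$ in a $G$-field extension, then $\sigma(x)=\pm ix$ and $\tau(x)=\pm x$, which gives $\sigma\tau(x)=-\tau\sigma(x)$.
So there is no such $x$.
For $c\in\QQ$, the proof of Lemma~\ref{lem:integers} shows that the system
\[
\sigma(w)=w+1,\qquad y^2=w,\qquad z^2=b\,(w+c)
\]
in the unknowns $w,y,z$ is consistent if and only if $c\notin\ZZ$.
\end{example}

\section{Bounds for finite and free groups}\label{sec:positive}

\begin{proposition}\label{prop:positive}
Finite groups and finitely generated free groups have computable uniform bounds.
If $G$ is free and $S$ consists of a basis and its inverses, one can take $B(r,s)=s$.
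\end{proposition}

\begin{proof}
Let $G$ be finite, and take $B\geqslant s$ with $G(B)=G$.
A kernel $P$ of radius $B$ is then a $G$-stable prime ideal of $k[\bm{y}_\infty]$, and $F$ has a solution in the fraction field of $k[\bm{y}_\infty]/P$.

Let $G$ be free, let $S$ be as in the statement, and let $P$ be a kernel of radius $B=s$.
Let $K$ be the fraction field of $k[\bm{y}_B]/P$, and let $\bm{a}_h$ be the image of $h\bm{y}$ in $K$.
By~\eqref{eq:kernel}, each basis element $\sigma$ defines an isomorphism
\[
k(\bm{a}_h\mid h\in D_\sigma)\longrightarrow k(\bm{a}_{\sigma h}\mid h\in D_\sigma),\qquad \bm{a}_h\mapsto\bm{a}_{\sigma h},
\]
that acts on $k$ as $\sigma$.
Let $\Omega\supset K$ be an uncountable algebraically closed field of cardinality greater than that of $K$.
Each of these isomorphisms extends to an automorphism of $\Omega$.
Since $G$ is free, the extensions make $\Omega$ a $G$-field extension of $k$.
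Induction on the length of a reduced word shows that $h(\bm{a}_1)=\bm{a}_h$ for all $h\in G(B)$.
Therefore, $\bm{a}_1$ is a solution of $F$.

For any other generating set, the two word lengths differ by at most a constant factor $\kappa$.
A kernel restricts to a kernel on every smaller set of variables, so $B(r,s)=\kappa^2s$ works.
\end{proof}

We will use the following known results.

\begin{fact}\label{fact:companions}
If $G$ is finite~\cite{Sjogren,HK} or finitely generated and free~\cite{Hrushovski,KP,Sjogren}, then $T_G$ has a model companion.
For every $m$, so does the theory of $\Delta$-$G$-fields; see~\cite{HLS} for finite groups and~\cite{LSM} for free groups.
\end{fact}

\section{Absence of bounds for the remaining groups}\label{sec:negative}

\subsection{Setup}

A field extension $L/k$ is \emph{regular} if $L\otimes_k\overline{k}$ is a domain.
A tensor product over $k$ of regular extensions is a domain.
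The first lemma is the standard construction of tensor induction.

\begin{lemma}\label{lem:induction}
Let $H$ be a subgroup of $G$, let $k$ be a $G$-field, and let $L$ be an $H$-field extension of $k$ that is regular over $k$.
Then $L$ embeds over $k$, as an $H$-field, in a $G$-field extension of $k$.
\end{lemma}

\begin{proof}
For a coset $\gamma\in G/H$, let $L_\gamma$ be the set of pairs $(g,a)\in\gamma\times L$ modulo the identifications $(gh,a)=(g,h(a))$ for $h\in H$.
For any $g\in\gamma$, the bijection $a\mapsto(g,a)$ makes $L_\gamma$ a field, and $\lambda\mapsto(g,g^{-1}(\lambda))$ makes it a regular extension of $k$.
Neither structure depends on the choice of $g$.

For $g'\in G$, the map $(g,a)\mapsto(g'g,a)$ is an isomorphism $L_\gamma\to L_{g'\gamma}$ that acts on $k$ as $g'$.
These maps define an action of $G$ on the domain $\bigotimes_{\gamma}L_\gamma$, and hence on its fraction field.
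The embedding $a\mapsto(1,a)$ of $L$ commutes with $H$.
\end{proof}

\begin{lemma}\label{lem:kummer}
Let $K$ be a field of characteristic zero, $\ell$ a prime, and $\bm{t}$ a finite tuple of indeterminates.
Let $(p_j)_{j\in J}$ be pairwise non-proportional polynomials of degree one in $K[\bm{t}]$.
Then
\[
L:=K(\bm{t})[Z_j\mid j\in J]\big/\langle Z_j^\ell-p_j\mid j\in J\rangle
\]
is a field, and it is regular over $K$.
\end{lemma}

\begin{proof}
The $p_j$ are pairwise non-associate primes of $\overline{K}[\bm{t}]$, so they are independent modulo $\ell$-th powers in $\overline{K}(\bm{t})^*$.
By Kummer theory, the $\ell$-th roots of any $n$ of them generate an extension of $\overline{K}(\bm{t})$ of degree $\ell^n$.
Since $K(\bm{t})\otimes_K\overline{K}=\overline{K}(\bm{t})$, it follows that $L\otimes_K\overline{K}$ is a field.
Hence, $L$ is a domain.
It is integral over $K(\bm{t})$, so it is a field.
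\end{proof}

\subsection{Obstructions from homology}

We use Dunwoody's theorem~\cite{Dunwoody} in the following form: if the augmentation ideal of $\FF_2H$ is a projective module, then $H$ acts on a tree, without inversions, with finite vertex stabilizers.

\begin{lemma}\label{lem:dichotomy}
Let $H$ be a finitely generated group that is not free.
Then at least one of the following holds:
\begin{enumerate}
\item[(I)] there are a prime $\ell$ and an $\FF_\ell H$-module $M$ such that $H_2(H,M)\neq0$;
\item[(II)] the augmentation ideal $I$ of $\FF_2H$ is not a finitely presented module.
\end{enumerate}
If $H$ is finitely presented, then \textup{(I)} holds.
\end{lemma}

\begin{proof}
The anti-automorphism $h\mapsto h^{-1}$ preserves $I$, so it does not matter whether we regard $I$ as a left or a right module.
Suppose that neither condition holds.
For every $\FF_2H$-module $M$, we have
\[
\Tor_1^{\FF_2H}(I,M)\cong H_2(H,M)=0.
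\]
So $I$ is flat.
Being finitely presented, it is projective, and $H$ acts on a tree with finite vertex stabilizers.

If $H$ had a subgroup $H_0$ of prime order $\ell$, Shapiro's lemma would give
\[
H_2(H,\FF_\ell[H/H_0])\cong H_2(H_0,\FF_\ell)\neq0.
\]
So $H$ is torsion-free.
It therefore acts freely on the tree and is free, a contradiction.

Finally, a finite presentation of $H$ gives a finite presentation of $I$, so (II) fails for finitely presented groups.
\end{proof}

\begin{proposition}[Roots that cannot be adjoined]\label{prop:obstruction}
Suppose that $H$ satisfies \textup{(I)} with the prime $\ell$.
Let $H$ act trivially on $C:=\overline{\QQ}$.
There are an $H$-field $k_0\supset C$ and elements $b_1,\ldots,b_n\in k_0^*$ such that no $H$-field extension of $k_0$ contains $\ell$-th roots of all the $b_i$.
\end{proposition}

\begin{proof}
Homology commutes with direct limits, so we may assume that $M$ is finitely generated.
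Choose an exact sequence of $\ZZ H$-modules
\[
0\to A\to W\to M\to0,
\]
where $W$ is free with basis $e_1,\ldots,e_n$.
Then $A$ is torsion-free as an abelian group, and $\ell W\subset A$.
Moreover, $H_1(H,A)\cong H_2(H,M)$ is a nonzero vector space over $\FF_\ell$.

Let $W_\bullet$ be a free resolution of $A$.
Since $H$ acts trivially on $C^*$, we have
\[
\Hom_{\ZZ H}(W_\bullet,C^*)=\Hom_\ZZ(\ZZ\otimes_{\ZZ H}W_\bullet,C^*).
\]
The group $C^*$ is divisible, so $\Hom_\ZZ(-,C^*)$ is exact.
Therefore,
\[
\Ext^1_{\ZZ H}(A,C^*)\cong\Hom_\ZZ(H_1(H,A),C^*)\neq0.
\]
Choose a non-split extension of $\ZZ H$-modules
\begin{equation}\label{eq:extension}
1\to C^*\to E\xrightarrow{\ \pi\ }A\to0.
\end{equation}

By the divisibility of $C^*$, the sequence~\eqref{eq:extension} splits as a sequence of abelian groups.
So we can identify $E$ with the multiplicative group of nonzero terms $\lambda X^a$ of the group algebra $C[A]$.
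The action of $H$ on $E$ fixes $C^*$, so it extends by $C$-linearity to an action on $C[A]$ by ring automorphisms.
Since $A$ is torsion-free, $C[A]$ is a domain.
Let $k_0$ be its fraction field, and choose $b_i\in E$ with $\pi(b_i)=\ell e_i$.

Suppose that an $H$-field $L\supset k_0$ contains elements $x_i$ with $x_i^\ell=b_i$.
Let $\varphi\colon W\to L^*$ be the homomorphism of $\ZZ H$-modules with $\varphi(e_i)=x_i$.
For every $v\in W$, we have
\[
\varphi(v)^\ell\in E\qquad\text{and}\qquad\pi\big(\varphi(v)^\ell\big)=\ell v,
\]
because this holds on the basis.
Let $a\in A$, and choose $\varepsilon\in E$ with $\pi(\varepsilon)=a$.
Then $(\varphi(a)/\varepsilon)^\ell\in\ker\pi=C^*$.
As $C$ is algebraically closed, $\varphi(a)/\varepsilon\in C^*$.
Hence, $\varphi(a)\in E$ and $\pi(\varphi(a))=a$.
So $\varphi|_A$ splits~\eqref{eq:extension} as a sequence of $\ZZ H$-modules, a contradiction.
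\end{proof}

\subsection{Main result}\label{subsec:main}

\begin{proposition}[Inconsistency that escapes to infinity]\label{prop:family}
Let $G$ be a group with a finitely generated subgroup $H$ that is neither finite nor free.
There are a finite system $\Phi(\bm{y};\bm{c})$ of difference polynomials with integer coefficients and, for each $N\geqslant1$, a $G$-field $k_N$ and a tuple $\bm{c}_N$ from $k_N$ with the following properties.
\begin{enumerate}
\item[(a)] For every $N$, the system $\Phi(\bm{y};\bm{c}_N)$ is inconsistent over $k_N$.
\item[(b)] Let $K_N\supset k_N$ be any $G$-field extensions, let $K$ be their ultraproduct with respect to a nonprincipal ultrafilter, and let $\bm{c}$ be the class of $(\bm{c}_N)_N$. Then $\Phi(\bm{y};\bm{c})$ is consistent over $K$.
\item[(c)] If $G=H$, then, for every $B\geqslant1$ and all sufficiently large $N$, the system $\Phi(\bm{y};\bm{c}_N)$ has a kernel of radius $B$.
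\end{enumerate}
If $H$ satisfies \textup{(I)}, the fields $k_N$ have characteristic zero.
\end{proposition}

\begin{proof}
In this proof, $S$ is a generating set of $H$, and lengths are taken in $H$.
By Lemma~\ref{lem:dichotomy}, there are two cases.

\smallskip
\emph{Case 1: $H$ satisfies \textup{(I)}.}
Take $\ell$, $k_0$, and $b_1,\ldots,b_n$ from Proposition~\ref{prop:obstruction}, and set $b_0:=1$.
Adjoin to $k_0$ algebraically independent elements $h(w)$, $h\in H$, which $H$ permutes by left multiplication.
The resulting $H$-field is regular over the algebraically closed field $C$, so Lemma~\ref{lem:induction} embeds it in a $G$-field $k$.
We set $k_N:=k$ for all $N$.

Since $H$ is infinite and its balls are finite, we can choose $h_{N,0}=1$ and $h_{N,1},\ldots,h_{N,n}\in H$ such that
\[
|h_{N,j}h_{N,i}^{-1}|>N\qquad\text{for } i\neq j.
\]
Set $w_{N,i}:=h_{N,i}(w)$.
The equality $h(w_{N,i})=h'(w_{N,j})$ is equivalent to $h'^{-1}h=h_{N,j}h_{N,i}^{-1}$.
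Hence,
\begin{equation}\label{eq:distinct}
\text{the elements } h(w_{N,i}),\quad |h|\leqslant N/2,\ \ 0\leqslant i\leqslant n,\quad\text{are pairwise distinct.}
\end{equation}
Let $\Phi$ be the system
\begin{equation}\label{eq:system1}
\sigma(x)=x\quad(\sigma\in S),\qquad y_i^\ell=b_i\,(x+w_i)\quad(0\leqslant i\leqslant n)
\end{equation}
in the unknowns $x,y_0,\ldots,y_n$ with the parameters $b_i$ and $w_i$.
The tuple $\bm{c}_N$ consists of the $b_i$ and the $w_{N,i}$.

(a) Suppose that $x,y_0,\ldots,y_n$ is a solution in a $G$-field extension of $k$.
The group $H$ fixes $x$ but not $w$, so $y_0^\ell=x+w\neq0$.
Applying $h_{N,i}$ gives
\[
h_{N,i}(y_0)^\ell=x+w_{N,i}\neq0.
\]
So $y_i/h_{N,i}(y_0)$ is an $\ell$-th root of $b_i$ for every $i\geqslant1$.
This contradicts Proposition~\ref{prop:obstruction}.

(b) Let $w_i\in K$ be the class of $(w_{N,i})_N$.
By~\eqref{eq:distinct}, the elements $h(w_i)$, where $h\in H$ and $0\leqslant i\leqslant n$, are pairwise distinct.
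By Lemma~\ref{lem:kummer},
\begin{equation}\label{eq:L}
L:=K(t)[Z_{h,i}\mid h\in H,\ 0\leqslant i\leqslant n]\big/\big\langle Z_{h,i}^\ell-h(b_i)(t+h(w_i))\big\rangle
\end{equation}
is a regular field extension of $K$.
The formulas $g(t):=t$ and $g(Z_{h,i}):=Z_{gh,i}$ for $g\in H$ permute the defining relations, so they make $L$ an $H$-field.
It contains the solution $x=t$, $y_i=Z_{1,i}$ of~\eqref{eq:system1}.
Lemma~\ref{lem:induction} embeds $L$ in a $G$-field extension of $K$.

(c) Let $G=H$ and $N\geqslant2B$.
For $D\subset G(B)$, define $L_D$ as in~\eqref{eq:L}, with $k$ and $w_{N,i}$ in place of $K$ and $w_i$, and with $h$ ranging over $D$.
By~\eqref{eq:distinct} and Lemma~\ref{lem:kummer}, $L_D$ is a subfield of the field $L_{G(B)}$.
Let $P$ be the prime ideal of polynomials in $k[(x,\bm{y})_B]$ that vanish under
\[
hx\mapsto t,\qquad hy_i\mapsto Z_{h,i}\in L_{G(B)}.
\]
It contains the system~\eqref{eq:system1}.
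For $g\in G$ and $D=D_g$ as in~\eqref{eq:Dg}, there is an isomorphism $L_D\to L_{gD}$ that acts on $k$ as $g$, fixes $t$, and sends $Z_{h,i}$ to $Z_{gh,i}$.
It takes the value of $f$ to the value of $g(f)$, which proves~\eqref{eq:kernel}.

\smallskip
\emph{Case 2: $H$ satisfies \textup{(II)} but not \textup{(I)}.}
Let $\Lambda:=\FF_2H$, and let $R$ be the kernel of the surjection
\[
d\colon\Lambda^S\to I,\qquad e_\sigma\mapsto\sigma-1.
\]
By (II), the countable module $R$ is not finitely generated.
Enumerate $R$, and let $R_N\subsetneq R$ be the submodule generated by the first $N$ elements.
The fraction field of the symmetric algebra of $\Lambda^S/R_N$ over $\FF_2$ is an $H$-field.
It is purely transcendental over $\FF_2$, so Lemma~\ref{lem:induction} embeds it in a $G$-field $k_N$.

By construction, we have a $\Lambda$-linear map $\delta_N\colon\Lambda^S\to k_N$ with kernel $R_N$.
Set $c_{N,\sigma}:=\delta_N(e_\sigma)$, and let $\Phi$ be the system
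\begin{equation}\label{eq:system2}
\sigma(y)-y=c_\sigma\qquad(\sigma\in S).
\end{equation}

(a) If $y$ is a solution, then $\delta_N(\xi)=d(\xi)\cdot y$ for all $\xi\in\Lambda^S$, because both sides are $\Lambda$-linear and agree on the basis.
So $\delta_N$ vanishes on $R$, contradicting $R_N\neq R$.

(b) Every element of $R$ is killed by $\delta_N$ for all large $N$.
So the $\Lambda$-linear map $\Lambda^S\to K$ with $e_\sigma\mapsto c_\sigma$ factors through a $\Lambda$-linear map $\delta\colon I\to K$.
For $h\in H$, set $h(t):=t+\delta(h-1)$.
The identity $gh-1=g(h-1)+(g-1)$ shows that this makes $K(t)$ an $H$-field, and $y=t$ solves~\eqref{eq:system2}.
Now apply Lemma~\ref{lem:induction}.

(c) Let $G=H$.
For $h\in G(B)$, choose $\xi_h\in\Lambda^S$ with $d(\xi_h)=h-1$, taking $\xi_1=0$ and $\xi_\sigma=e_\sigma$.
Let $P$ be the prime ideal of polynomials in $k_N[y_B]$ that vanish under
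\[
hy\mapsto t+\delta_N(\xi_h)\in k_N(t).
\]
It contains the system~\eqref{eq:system2}.

For $g\in G$ and $h\in D_g$, the element $\eta_{g,h}:=\xi_{gh}-g\xi_h$ satisfies $d(\eta_{g,h})=g-1$.
So the finitely many differences $\eta_{g,h}-\eta_{g,h'}$ lie in $R$, and hence in $R_N$ once $N$ is large.
For such $N$, the value $\lambda_g:=\delta_N(\eta_{g,h})$ does not depend on $h\in D_g$.
Consider the automorphism of $k_N(t)$ that acts on $k_N$ as $g$ and sends $t$ to $t+\lambda_g$.
It sends $t+\delta_N(\xi_h)$ to $t+\delta_N(\xi_{gh})$ for every $h\in D_g$, which proves~\eqref{eq:kernel}.
\end{proof}

\begin{lemma}\label{lem:nocompanion}
If $G$ has a finitely generated subgroup that is neither finite nor free, then $T_G$ has no model companion.
\end{lemma}

\begin{proof}
In Proposition~\ref{prop:family}, choose each $K_N\supset k_N$ to be existentially closed.
If $T_G$ had a model companion, the ultraproduct $K$ would be existentially closed as well.
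By (b), $\Phi(\bm{y};\bm{c})$ would then have a solution in $K$.
By \L o\'s's theorem, $\Phi(\bm{y};\bm{c}_N)$ would have a solution in $K_N$ for some $N$, contradicting (a).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Proposition~\ref{prop:positive} gives (1)$\Rightarrow$(3), and (3)$\Rightarrow$(2) is trivial.
Fact~\ref{fact:companions} gives (1)$\Rightarrow$(4), and Lemma~\ref{lem:nocompanion} gives (4)$\Rightarrow$(1).

It remains to prove (2)$\Rightarrow$(1).
Suppose that $G$ is neither finite nor free, and apply Proposition~\ref{prop:family} with $H=G$.
The systems $\Phi(\bm{y};\bm{c}_N)$ have a number of unknowns $r$ and a size $s$ that do not depend on $N$.
By (a) and (c), for every $B\geqslant s$, one of them is inconsistent and has a kernel of radius $B$.
So there is no admissible value of $B(r,s)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arbitrary}]
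Suppose that $T_G$ has a model companion.
Since $G$ is not locally finite, each finitely generated subgroup lies in an infinite finitely generated subgroup.
The latter is free by Lemma~\ref{lem:nocompanion}, and subgroups of free groups are free.

Conversely, suppose that all finitely generated subgroups of $G$ are free.
We claim that a $G$-field $K$ is existentially closed if and only if it is existentially closed as an $H$-field for every finitely generated $H\leqslant G$.
By Fact~\ref{fact:companions}, the latter condition is elementary, so the claim will finish the proof.
The condition is sufficient because a finite system involves only finitely many elements of $G$.

Now let $K$ be existentially closed.
The extensions of a given $g\in G$ to $\overline{K}$ form a torsor under the profinite group $\Aut(\overline{K}/K)$.
So the families $(\tilde g)_{g\in G}$ of such extensions form a compact space.
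For a finitely generated $H\leqslant G$, the families that are multiplicative on $H$ form a closed subset, which is nonempty because $H$ is free.
These subsets have the finite intersection property.
Hence, the action of $G$ extends to $\overline{K}$, and existential closedness gives $K=\overline{K}$.

Every $H$-field extension of $K$ is thus regular, and it embeds in a $G$-field extension by Lemma~\ref{lem:induction}.
So $K$ is existentially closed as an $H$-field.
\end{proof}

\section{Application to delay PDEs}\label{sec:delay}

\subsection{Bounds in the presence of derivations}

We first check that derivations extend through the constructions of Section~\ref{sec:negative}.

\begin{lemma}\label{lem:derivations}
\begin{enumerate}
\item[]
\item Lemma~\ref{lem:induction} holds for $\Delta$-$G$-fields and $\Delta$-$H$-fields.
\item Let $K$ be a $\Delta$-$H$-field, and let $L\supset K$ be an $H$-field that is algebraic over a purely transcendental extension $K(\bm{t})$. If $h(t_i)-t_i\in\QQ$ for all $h\in H$ and all $i$, then $L$ can be made into a $\Delta$-$H$-field extension of $K$.
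\end{enumerate}
\end{lemma}

\begin{proof}
(1) The formula $\partial(g,a):=(g,\partial a)$ defines a derivation of $L_\gamma$ that extends the one on $k$.
Extend it to the tensor product by the Leibniz rule, and then to the fraction field.
The resulting derivations commute with each other and with $G$, since they do so on each $L_\gamma$.

(2) Set $\partial t_i:=0$ for all $\partial\in\Delta$.
Each $\partial$ then extends uniquely to $L$.
The derivations $[\partial,\partial']$ and $h\partial h^{-1}-\partial$ vanish on $K$ and on $\bm{t}$, so they vanish on $L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:delay}]
Suppose that $G$ is finite or free.
The model companion is given by Fact~\ref{fact:companions}.
The proof of Proposition~\ref{prop:positive} applies with one change: we take for $\Omega$ a strongly $|K|^+$-homogeneous differentially closed field containing $K$.
By quantifier elimination~\cite{McGrail}, isomorphisms between differential subfields of $K$ extend to differential automorphisms of $\Omega$.

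Suppose that $G$ is neither finite nor free.
Since $G$ is finitely presented, it satisfies (I) by Lemma~\ref{lem:dichotomy}.
So we are in Case~1 of the proof of Proposition~\ref{prop:family}, with $H=G$.
We equip $k$ with zero derivations and check the three properties.
\begin{itemize}
\item Property (a) is unaffected.
\item Property (b) holds for $\Delta$-$G$-fields $K_N\supset k$ by Lemma~\ref{lem:derivations}(2), applied to~\eqref{eq:L}.
\item For (c), equip $L_{G(B)}$ with zero derivations. The differential polynomials that vanish under the same substitution form a prime differential ideal, and the same isomorphisms prove~\eqref{eq:kernel}.
\end{itemize}
The proofs of Lemma~\ref{lem:nocompanion} and Theorem~\ref{thm:main} now show that there is no model companion and that there are no uniform bounds.
\end{proof}

\subsection{Undecidability of extending solutions}

Let $G$ be as in Theorem~\ref{thm:undecidable}, and let $\sigma\in G$ have infinite order.
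By Lemma~\ref{lem:dichotomy}, $G$ satisfies (I).
Take $\ell$, $k_0$, and $\bm{b}=b_1,\ldots,b_n$ from Proposition~\ref{prop:obstruction} with $H=G$, and equip $k_0$ with zero derivations.

The theory $T_G$, the diagram of the $G$-field $k_0$, and the equations $x_i^\ell=b_i$ have no common model.
By compactness, a finite part of the diagram already gives a contradiction.
Add the conditions $b_i\neq0$ to this part, and replace each inequation $f\neq0$ by $fv=1$ with a new unknown $v$.
We obtain a finite system $O(\bm{b},\bm{u})$ with integer coefficients such that:
\begin{itemize}
\item $O$ has a solution in $k_0$;
\item if $(\bm{b},\bm{u})$ is a solution of $O$ in a $G$-field, then the $b_i$ are nonzero and are not all $\ell$-th powers in that field.
\end{itemize}
Let $\Theta(\bm{b},c)$ be the system
\begin{equation}\label{eq:theta}
\sigma(w_i)=w_i+1,\qquad y_i^\ell=w_i,\qquad z_i^\ell=b_i\,(w_i+c)\qquad(1\leqslant i\leqslant n)
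\end{equation}
in the unknowns $w_i,y_i,z_i$.

\begin{lemma}\label{lem:integers}
Let $K$ be a $\Delta$-$G$-field, let $(\bm{b},\bm{u})$ be a solution of $O$ in $K$, and let $c\in K$ satisfy $\sigma(c)=c$.
Then $\Theta(\bm{b},c)$ is consistent over $K$ if and only if $c\notin\ZZ$.
\end{lemma}

\begin{proof}
Let $c\in\ZZ$, and suppose that~\eqref{eq:theta} has a solution in an extension of $K$.
Then $\sigma^c(y_i)^\ell=w_i+c$, which is nonzero because $\sigma$ does not fix $w_i$.
So $z_i/\sigma^c(y_i)$ is an $\ell$-th root of $b_i$ for every $i$.
This is impossible, since $(\bm{b},\bm{u})$ still solves $O$ in the extension.

Let $c\notin\ZZ$.
The polynomials
\[
t_i+j,\qquad\sigma^j(b_i)\,(t_i+j+c)\qquad(1\leqslant i\leqslant n,\ j\in\ZZ)
\]
are pairwise non-proportional.
By Lemma~\ref{lem:kummer}, adjoining their $\ell$-th roots $Y_{i,j}$ and $Z_{i,j}$ to $K(t_1,\ldots,t_n)$ gives a regular extension $L$ of $K$.
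Since $\sigma(c)=c$, the formulas
\[
\sigma(t_i):=t_i+1,\qquad\sigma(Y_{i,j}):=Y_{i,j+1},\qquad\sigma(Z_{i,j}):=Z_{i,j+1}
\]
extend $\sigma$ to an automorphism of $L$.
As $\sigma$ has infinite order, $L$ is an $H$-field for $H=\langle\sigma\rangle$.
It contains the solution $w_i=t_i$, $y_i=Y_{i,0}$, $z_i=Z_{i,0}$.
By Lemma~\ref{lem:derivations}, $L$ embeds in a $\Delta$-$G$-field extension of $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
(1) Take $k:=k_0$, and let $K\supset k$ be existentially closed.
By Lemma~\ref{lem:integers}, an element $c\in K$ is an integer if and only if $\sigma(c)=c$ and there is a solution $(\bm{b},\bm{u})$ of $O$ in $K$ for which $\Theta(\bm{b},c)$ has no solution in $K$.
This is a first-order condition without parameters.
So the theory of $K$ interprets the theory of the ring $\ZZ$, and it is undecidable.

(2) Given $Q\in\ZZ[c_1,\ldots,c_q]$, let $\Phi$ be the system
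\[
O(\bm{b},\bm{u}),\qquad\sigma(c_j)=c_j\quad(1\leqslant j\leqslant q),\qquad Q(c_1,\ldots,c_q)=0.
\]
Let $\Psi$ consist of $\Theta(\bm{b},c)$ and the equation $\prod_{j}(c-c_j)=0$, where $c$ is an additional unknown.
By Lemma~\ref{lem:integers}, a solution of $\Phi$ makes $\Psi$ consistent if and only if some $c_j$ is not an integer.

Every integer root of $Q$ occurs in a solution of $\Phi$ in $k_0$.
Hence, all solutions of $\Phi$ make $\Psi$ consistent if and only if $Q$ has no integer root.
The latter property is undecidable by the negative solution of Hilbert's tenth problem~\cite{Matiyasevich}.
\end{proof}

\end{document}
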